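# The moduli space of (1,11)-polarized abelian surfaces is rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the moduli space $\mathcal A_{11}$ of $(1,11)$-polarized complex abelian surfaces is birational to a one-parameter family of cubic surfaces singular at three points, and deduce that it is rational. The method extends to the other polarizations: $\mathcal A_d$ is rational if and only if $d\le 12$ or $d=14,15,16,18,20,24,30,36$.

Write $\mathcal A_d$ for the moduli space of complex abelian surfaces with a polarization of type $(1,d)$, and $\mathcal A_d^{lev}$ for its cover defined by canonical level structures. Gross and Popescu [GP1] proved that $\mathcal A_{11}^{lev}$ is birational to Klein's cubic threefold. Hence $\mathcal A_{11}=\mathcal A_{11}^{lev}/\mathrm{PSL}_2(\mathbf Z_{11})$ is unirational. The cubic is irrational, and their theorem leaves the rationality of the quotient undecided. We settle this by finding an equation for it.

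**Theorem 0.1** *The moduli space $\mathcal A_{11}$ is birational to the hypersurface*
$$(\lambda^2-48)\,\Phi+12x(\lambda\Pi-\Omega)=0$$
*in $\mathbf P^1_\lambda\times\mathbf P^3_{p,q,x,y}$, where*
$$\begin{aligned}
\Phi&=y(q^2+72pq+18py-16qx)+3q(q+8p)^2,\\
\Pi&=4qx+(15q-6p)y-72pq-7q^2,\\
\Omega&=xy+(27q-6p)x+(104q-36p)y+24p^2-492pq-48q^2 .
\end{aligned}$$
*This cubic surface over $\mathbf C(\lambda)$ is singular at three conjugate points, and $\mathcal A_{11}$ is rational.*

The same approach leads to a complete classification.

**Theorem 0.2** *$\mathcal A_d$ is rational if and only if $d\le 12$ or $d\in\{14,15,16,18,20,24,30,36\}$.*

For every other $d$, Gritsenko [Gri] showed that a smooth projective model of $\mathcal A_d$ has $p_g>0$. So for these threefolds rationality, unirationality, uniruledness and the vanishing of $p_g$ are all equivalent.

Rationality is known for $d\le3$ ([Ig], [BL]) and is recorded for $d=9$ in [GP2]. For $d=5,9,10$ the models in [HM], [GP1] and [GP2] reduce the question to finite quotients of $\mathbf P^3$, on which see [Pr] and [Ka]. Gross and Popescu obtained unirationality for $6\le d\le12$ and $d=14,16,18,20$, by studying covers with full or partial level structure ([GP1], [GP2], [GP3]; see also [MS] for $d=7$). The Kodaira dimension for $d=15,24,30,36$ is listed as unknown in [Sa].

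We work without level structures. Following Gritsenko and Hulek [GH], we view $\mathcal A_d$ as a double cover of a moduli space of K3 surfaces. We parametrize the latter by an elliptic fibration and then identify the cover, a strategy that Elkies and Kumar [EK] used for Hilbert modular surfaces. For $d=11$, the cubic surfaces appear after a birational transformation centred on the cuspidal curve of the branch surface.

## 1 Preliminaries

Let $d\ge2$ and $T_d=\mathbb U^2\oplus\langle-2d\rangle$, where $\mathbb U$ is the hyperbolic plane. Let $G_d$ be the group of isometries of $T_d$ that act trivially on the discriminant group and preserve a component of the period domain. The quotient $\mathcal F_d$ of this component is the moduli space of $T_d^\perp$-polarized K3 surfaces [Dol]. The paramodular group modulo $\pm1$ is the subgroup of $G_d$ of determinant one ([GH], §1, and [GN], §1).

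Since $-1\notin G_d$, there is a universal K3 surface $S$ over $K=\mathbf C(\mathcal F_d)$. The Galois action on $\mathrm{NS}(S)$ is trivial, and
$$K':=\mathbf C(\mathcal A_d)=K(\sqrt\varepsilon)$$
is the quadratic extension defined by the determinant of the Galois action on $H^2(S)$. We write $f\equiv g$ if $f/g$ is a square.

Let $\mathbf v$ be a primitive vector of norm $2d$ in $E_8^2$ or $D_{16}^+$. Then $\mathrm{NS}(S)\cong\mathbb U\oplus\mathbf v^\perp(-1)$. This gives an elliptic fibration on $S$, with fibre $F$ and zero section $O$, having the following standard properties (see [SS]).

- The reducible fibres are given by the roots of $\mathbf v^\perp$, and we may prescribe the simple roots.
- The Mordell–Weil group is $\mathbf v^\perp$ modulo the root lattice.
- A vector of norm 4 whose products with all roots lie in $\{0,\pm1\}$ represents a section disjoint from $O$.

Part 2) below is a geometric form of the product formula for root numbers [De].

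**Lemma 1.1**

1) *Let $\mathbf C\subset K_0\subset K$. If $S$ and generators of $\mathrm{NS}(S)_{\mathbf Q}$ are defined over $K_0$, then $K_0=K$.*

2) *The class $\varepsilon$ is the determinant of the Galois action on $\bigoplus_zH_1(S_z,\mathbf Q)$, the sum being over the multiplicative fibres. Thus a closed point $z$ with residue field $L$, whose fibre splits over $L(\sqrt\gamma)$, contributes $\mathrm{disc}(L/K)\,N_{L/K}(\gamma)$.*

*Proof.* 1) The classifying map $\mathrm{Spec}\,K\to\mathcal F_d$ factors through $\mathrm{Spec}\,K_0$.

2) Spread $S$ out to an equisingular family and fix a member. Let $\pi$ be the free fundamental group of the set of regular values of its fibration, and let $V$ be the rational $H_1$ of a smooth fibre. Let $H\subset H^2$ be the orthogonal complement of $O$ and the fibre components. The Leray spectral sequence gives a monodromy-equivariant exact sequence
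$$0\to H\to H^1(\pi,V)\to\bigoplus_zH_1(S_z,\mathbf Q)\to0 .$$
Monodromy acts on $H^1(\pi,V)=Z^1(\pi,V)/V$ through automorphisms of $\pi$ and compatible elements of $\mathrm{SL}(V)$.

A free basis of $\pi$ identifies $Z^1$ with $V^r$. An elementary Nielsen transformation changes this identification by a block permutation, or by a block triangular matrix with diagonal blocks in $\pm\mathrm{SL}(V)$. These matrices have determinant 1 because $\dim V=2$. So monodromy has determinant 1 on $H^1(\pi,V)$, and the claim follows. ∎

A smooth projective geometrically rational surface over $\mathbf C(\lambda)$ has a rational point [GHS]. If its canonical class has square at least 5, it is rational over $\mathbf C(\lambda)$ ([Is], [MT]). We need two classical consequences; for the first, compare [CT].

**Lemma 1.2**

1) *A normal cubic surface over $\mathbf C(\lambda)$ with a Galois-stable triple of singular points is rational over $\mathbf C(\lambda)$.*

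2) *If the Brauer class of a smooth conic over $\mathbf C(\mathbf P^2)$ is unramified off a plane curve of degree at most 4, then the function field of the conic is rational over $\mathbf C$.*

*Proof.* 1) The surface is not a cone. On its minimal resolution, the three lines joining the singular points become disjoint $(-1)$-curves. Contracting them gives a surface of degree 6.

2) Project from a general point of the curve. The residue along the exceptional line is a double cover with at most one branch point, so it is trivial. Over $\mathbf C(\lambda)$ we get a conic bundle whose relatively minimal model has at most three singular fibres, hence degree at least 5. ∎

## 2 Moduli of (1,11)-polarized abelian surfaces

The first steps work for several $d$ at once. Let $i\ge1$ and $j,l\ge2$, with $i+j+l=8$, and put $d=4i+j$. The case $d=11$ is $(i,j,l)=(2,3,3)$. We give $p,q,e$ weight 1 and $m,n$ weight 2.

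**Lemma 2.1**

1) *$S$ has an equation $y^2=x(x^2+ax+b)$, with $a=A^2-\beta_1-\beta_2$, $b=\beta_1\beta_2$ and*
$$A=(1+t)(pt+q),\qquad\beta_1=mt^2(1+t),\qquad\beta_2=nt^{j-2}(1+t)^{l-1}.$$
*If $j\ge3$, then $K=\mathbf C(p:q:m:n)$. If $j=2$, then $n=q^2-e^2$ and $K=\mathbf C(p:q:e:m)$.*

2) *For the sextic $\delta=(a^2-4b)/(1+t)^2$ we have $\varepsilon\equiv m^{l+1}n\,\mathrm{disc}(\delta)$.*

*Proof.* 1) Take $\mathbf v=(2^{2i},1^{2j},0^{2l})\in D_{16}^+$, with exponents denoting repetition. The root system is $A_{2i-1}+A_{2j-1}+D_{2l}$. Place the corresponding fibres at $t=\infty,0,-1$.

A lattice vector $\tau$ with entries $\pm\frac12$, summing to zero on each of the first two blocks, gives a 2-torsion section. This section meets the middle components at $\infty$ and $0$. So $S$ is $y^2=x(x^2+ax+b)$, where the octic $b$ vanishes to orders $i,j,l$ at $\infty,0,-1$, and $a(-1)=0$.

Let $\rho=e_1-e_{2i+1}-e_{2i+2}+e_{16}$. We may choose $\tau$ so that $\rho+\tau$ has entries $\pm\frac12$. Then $\rho$ and $\rho+\tau$ both give sections disjoint from $O$, so their $x$-coordinates $\beta_1$ and $\beta_2=b/\beta_1$ are quartic forms.

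The first section meets component $\pm1$ at $\infty$ and component $\pm2$ at $0$. Hence $\beta_1$ vanishes there to orders 1 and 2, and its remaining zero is $-1$. Finally, $a+\beta_1+\beta_2$ is a square vanishing at $-1$. This gives the equation.

All fibre components are defined over $K$, so $a(0)$ is a square. It equals $q^2$ if $j\ge3$, and $q^2-n$ if $j=2$. Also $a(\infty)=p^2$ if $i\ge2$, and the four sections $O,\tau,\rho,\rho+\tau$ distinguish the simple components at $-1$. Now apply Lemma 1.1, 1).

2) The roots $\theta$ of $\delta$ give six nodal fibres, which split over $\sqrt{a(\theta)}$. By Lemma 1.1, 2),
$$\varepsilon\equiv a(\infty)\,\mathrm{disc}(\delta)\prod_\theta a(\theta).$$
Write $a=(1+t)a_0$, so that $\delta=a_0^2-4mn\,t^j(1+t)^{l-2}$. Both $\delta(-1)$ and the leading coefficient of $\delta$ are squares. Therefore
$$\prod_\theta a(\theta)\equiv\mathrm{Res}(\delta,a_0)\equiv mn\,a(\infty)^i\,a(0)^j\,a_0(-1)^{l-2}.$$
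Here $a(\infty)^{i+1}$ and $a(0)$ are squares, and $a_0(-1)=-m$ when $l\ge3$. ∎

Put $\mu^2=m$ and $\nu^2=n$. The roots of $\delta$ are the zeros of the branches of
$$\phi=pt+q+\mu\,t(1+t)^{-1/2}+\nu\,t^{(j-2)/2}(1+t)^{(l-3)/2}.\tag{2.1}$$
Suppose now that $j=3$, and set $c=l-2$. Thus $c=2,1,0$ for $d=7,11,15$. Solving $\phi=\phi'=0$ for $\mu$ and $\nu$ gives
$$m=\frac{(1+t)\,[q(1+ct)-pt(1+(2-c)t)]^2}{t^2\,(1+(1-c)t)^2},\qquad
n=\frac{(1+t)^{1-c}\,[pt^2-q(t+2)]^2}{t\,(1+(1-c)t)^2}.\tag{2.2}$$
Let $B(p,q,m,n)$ be the irreducible equation of the surface in $\mathbf P(1,1,2,2)$ parametrized by (2.2).

**Lemma 2.2** *For $d=7,11,15$, the polynomial $B$ has weight 10, and $\mathcal A_d$ is birational to $\{w^2=B\}\subset\mathbf P(1,1,2,2,5)$.*

*Proof.* Fix a general $(p,q)$. Counting poles shows that (2.2) is given by binary forms of degree 5. Its image is not a line, so it is birational onto a quintic in the $(m,n)$-plane. Hence $B$ has weight at least 10.

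On the conic $r^2=x^2+y^2$, with $t=x^2/y^2$, we have
$$y^2r\phi=r(px^2+qy^2)+\mu x^2y+\nu xy^{2-c}r^c.$$
This is a binary sextic, linear in $(p,q,\mu,\nu)$, whose zeros correspond bijectively to those of $\delta$. Its discriminant has degree 10 and is divisible by $B(p,q,\mu^2,\nu^2)$. So the two agree up to a constant.

It follows that $\mathrm{disc}(\delta)\equiv Bm^\alpha n^\beta$, where $\alpha$ and $\beta$ are the orders of $\mathrm{disc}(\delta)$ along $m=0$ and $n=0$. Along either divisor, the roots of $\delta=a_0^2-4mnt^3(1+t)^c$ collide in three pairs, at the three simple roots of $a_0$. The squared difference within a pair vanishes to order 1, with one exception. If $m\to0$ and $c>0$, one pair tends to $-1$, and its order is $1+c$. Thus $\beta=3$ and $\alpha=3+c=l+1$. By Lemma 2.1, $\varepsilon\equiv B$. ∎

*Proof of Theorem 0.1.* Let $c=1$, and put
$$\Xi=4(m-n)+5q^2+26pq-4p^2,\qquad g=9pn+4q\Xi .$$
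Define rational functions $x,y$ of weight 1 by
$$16qx-18py=3\Xi+q^2+72pq,\qquad 2nx+\Xi y=q(q+8p)^2.\tag{2.3}$$
This linear system has determinant $4g$, so $gx$ and $gy$ are polynomials of weight 4. Conversely, (2.3) expresses $\Xi$ in terms of $p,q,x,y$, and then gives $n=\Phi/(6x)$. So $(p:q:x:y)$ is a birational map from $\mathbf P(1,1,2,2)$ to $\mathbf P^3$.

We claim that, up to a constant,
$$B=g^2(\Pi^2+2n\Omega+48n^2).\tag{2.4}$$
The right side is a polynomial of weight 10. It is nonzero, being $144n^2(n-m)^3$ at $p=q=0$. It therefore suffices to show that it vanishes on the surface (2.2), which here reads
$$m=(pt-q)^2(1+t)^3/t^2,\qquad n=(pt^2-qt-2q)^2/t .$$
On this surface, with $T=pt$, the solution of (2.3) is
$$x=\frac{12(t+1)^2T^2-4(2t^2-3t+3)Tq+(t^2-3t+3)q^2}{t^2(T+4q)},$$
$$y=\frac{-2t(t+1)T^2+(4t^2+9t+12)Tq-2(t^2+3t+3)q^2}{t(T+4q)}.$$
Substitution gives $\Pi=(pt^2-qt-2q)W$ and $\Omega+24n=-tW^2/2$, where
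$$W=\frac{6\,[5q(q-T)t^2+(2T^2+Tq+9q^2)t+2T^2+Tq-q^2]}{t^2(T+4q)} .$$
Hence $\Pi^2=ntW^2=-2n(\Omega+24n)$, which proves (2.4).

Now write $w=g(\Pi+\lambda n)$. The equation $w^2=B$ becomes
$$(\lambda^2-48)n+2(\lambda\Pi-\Omega)=0.$$
Multiplying by $6x$ gives the equation in the theorem.

The fibre over $\lambda=\infty$ is $\Phi=-16xqy+\Phi_0(p,q,y)=0$. The plane cubic $\Phi_0=0$ contains neither of the lines $qy=0$, and it is smooth at their intersection. So this fibre has isolated singularities, and the generic fibre is normal.

For each root $\rho$ of
$$6\rho^3=(12-\lambda)(2\rho+1),$$
consider the point
$$\begin{aligned}
p&=(\rho^2-\rho-1)^2,& x&=(2\rho-3)(3\rho^4+6\rho^3-6\rho^2-12\rho-4),\\
q&=\rho,& y&=-(2\rho+1)(2\rho^2-\rho-2).
\end{aligned}$$
At this point $n=(\rho-1)^2(2\rho+1)^3$, $\Pi=-\lambda n$ and $2\Omega=-(\lambda^2+48)n$. Direct substitution shows that the four partial derivatives of the cubic vanish there.

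These formulas have prime degree 5 in $\rho$ and their image spans $\mathbf P^3$, so they parametrize a curve birationally. The three roots $\rho$ therefore give three distinct conjugate singular points. By Lemma 1.2, 1), $\mathcal A_{11}$ is rational. ∎

**Remark 2.3** In [GP1], $\mathcal A^{lev}_{11}$ is shown to be equivariantly birational to a Fano threefold $V_{14}\subset\mathrm{Gr}(2,6)$. So Theorem 0.1 also says that the quotient of this irrational threefold by $\mathrm{PSL}_2(\mathbf Z_{11})$ is rational.

## 3 Moduli of (1,7)- and (1,15)-polarized abelian surfaces

In this section $c=2$ or $c=0$, and the cuspidal curve leads to a conic bundle. Write $B_{p,q}$ for the plane quintic (2.2). Let
$$\Delta(p,q,m)=4m^2+m(q^2-20pq-8p^2)+4p(p-q)^3,$$
which is the discriminant of the cubic $r(p(r^2-1)+q)+\mu(r^2-1)$ in $r$.

**Lemma 3.1**

1) *The surface $B=0$ is singular along two distinct irreducible curves $C_2$ and $C_3$, each meeting the general $B_{p,q}$ in three points.*

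2) *The ideal of $C_3$ is generated by the signed minors $h_1,h_2,h_3$ of a matrix of forms of weight 2 congruent to $\begin{pmatrix}m&n&0\\0&m&n\end{pmatrix}$ modulo $(p,q)$.*

3) *$B=\ell^2+nQ$, where $\ell$ is bilinear in $h=(h_1,h_2,h_3)$ and $(p,q)$, and $Q$ is a nonzero quadratic form in $h$.*

*Proof.* 1) The $t$-derivatives of (2.2) vanish along the curve $C_3$ given by $n=4t^3(1+t)(t+4)^2$ and
$$(p,q,m)=\begin{cases}(2-3t-9t^2-2t^3,\ -t^2(t+3),\ 4(1+t)^3),&c=2,\\(3t+2,\ -t^2(2t+3),\ 4(1+t)(1+4t)^2),&c=0.\end{cases}$$
For $c=2$, let $C_2$ be the curve
$$(p,q,m,n)=\big(s^3-9s^2-s+1,\ (s-1)^3,\ 4(1+s)^4/s,\ (1-s)^3(1+3s)^3/s\big).$$
This point is attained in (2.2) at both roots of $(1+s)^4t^2-2(1-s)(s^3+s^2+5s+1)t+(1-s)^4$. For $c=0$, let $C_2$ be the curve
$$(p,q,m,n)=\big(s^3,\ 1,\ s^3(s+2)^3,\ (2s+1)^3\big),$$
attained at both roots of $s^4t^2-s(2s^2+3s+2)t+1$.

On each curve $p/q$ has degree 3, and $n/q^2$ is not a function of $p/q$. So each curve gives three conjugate singular points of $B_{p,q}$. By Bézout's theorem they are double points. Those on $C_3$ have one branch and those on $C_2$ have two, so the curves are distinct.

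2) On $C_3$, the function $p/q$ ramifies at the roots of $t^2+3t+4$ if $c=2$, and of $4t^2+7t+4$ if $c=0$. Since the $t$-derivatives of (2.2) vanish on $C_3$, the parametrization of $C_3$ is stationary at these roots. It therefore factors through a curve $\bar C$ with two cusps, of arithmetic genus 2.

The forms $p,q$ are a basis of sections of a base point free line bundle $\mathcal L$ of degree 3 on $\bar C$. By Riemann–Roch, the section ring of $\mathcal L$ is free over $\mathbf C[p,q]$, with generators in degrees $0,2,2$. The sections $p^2,\,m-p^2,\,pq,\,n,\,q^2$ vanish to orders $0,1,2,3,4$ at $t=0$. Hence $1,m,n$ is a basis. So $C_3\cong\bar C$ is arithmetically Cohen–Macaulay, and its ideal reduces to $(m,n)^2$ modulo $(p,q)$. Now apply the Hilbert–Burch theorem.

3) The function $n$ in (2.2) has two double zeros, where $m$ runs through the roots of $\Delta$. Also $n^2\sim16q^2m$ as $t\to0$, so the coefficient of $m^4$ in $B$ is a constant times $q^2$. After scaling $B$, we get $B|_{n=0}=(q\Delta)^2$.

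On $C_3$, the section $n$ vanishes to orders $3,2,1$ at $t=0,-4,-1$. The section $q\Delta$ vanishes at least to these orders:

- At $t=0$, $q$ vanishes doubly and $\Delta(2,0,4)=0$.
- At $t=-4$, we are at the singular point $(1:-8:-27)$ of $\Delta=0$.
- At $t=-1$, we use $B=n=0$.

By 2), $q\Delta/n$ is the restriction of a form $u$ of weight 3. Then $\ell=q\Delta-nu$ lies in the ideal of $C_3$. Moreover $B=\ell^2+nQ$, where $Q\neq0$ has weight 8 and is singular along $C_3$.

A plane quartic singular at three non-collinear points is a quadratic form in the conics through them. So $Q$ is a quadratic form in $h$ with coefficients in $\mathbf C(p/q)$. These coefficients have no poles, because the products $h_ih_j$ are linearly independent for every $(p:q)$. Indeed, the only possible relation is $h_1h_3=h_2^2$. It would make the ideal of that fibre of $C_3$ the square of a maximal ideal, whereas the fibres of $\bar C\to\mathbf P^1$ are Gorenstein. ∎

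**Theorem 3.2** *$\mathcal A_7$ and $\mathcal A_{15}$ are rational.*

*Proof.* Put $\kappa=h_1h_3-h_2^2$. The two syzygies among the $h_i$ are linear equations for $m,n$ with determinant $\kappa$. So $(h,\,p:q)$ is a birational map to $\mathbf P^2\times\mathbf P^1$, and $n=N/\kappa$ with $N$ of bidegree $(2,2)$.

Thus $K'$ is the function field of the conic
$$w^2=\Psi(p,q):=\ell^2+NQ/\kappa$$
over $\mathbf C(\mathbf P^2)$. We have $\det\Psi=Q\Sigma/\kappa^2$ for a sextic form $\Sigma(h)$. Putting $w=Qz-\ell$ turns the conic into $\kappa Qz^2-2\kappa\ell z-N=0$, whose determinant is $\pm\kappa\Sigma$.

For general $(p,q)$, the map $h$ is the quadratic transformation centred at the three cusps of $B_{p,q}$. It takes $B_{p,q}$ to the irreducible quartic $\kappa\Psi=0$. By Bézout's theorem, the other three singular points avoid the fundamental triangle, and no conic contains all six points. So $C_2$ maps onto an irreducible curve $Z\subset\mathbf P^2$ of degree at least 2, not contained in $\kappa=0$.

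In particular the quartics move with $(p:q)$. Hence $\Sigma\ne0$, and $\Psi$ does not vanish identically over $Z$.

Nor does $Q$ vanish on $Z$. Otherwise $\ell$ would vanish on $C_2$, and $nQ=B-\ell^2$ would be singular along $C_2$. The conic $Q=0$ would then be singular along $Z$, which is impossible.

Since $\Psi=0$ is singular along the image of $C_2$, we conclude that $Z^2$ divides $\Sigma$. As $\Psi$ has rank one along $Z$, the conic is unramified there unless $Z$ also divides $\Sigma/Z^2$. So the ramification lies in the curve $\kappa\Sigma/Z^2=0$, of degree at most 4. Apply Lemma 1.2, 2). ∎

## 4 Moduli of (1,d)-polarized abelian surfaces for d = 4, 6, 8, 10, 12, 14, 18

**Lemma 4.1** *Let $k=\mathbf C(\lambda)$, and let $t_1,\dots,t_r\in\mathbf P^1(k)$ be distinct, with $1\le r\le3$. Let $\delta$ be a separable binary form over $k$, not vanishing at the $t_i$, with $1\le\deg\delta\le5-r$. Consider the tuples $(Q,y_1,\dots,y_r,w)$, where $Q$ is a binary quadratic form, such that*
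$$Q(t_i)=y_i^2,\qquad \mathrm{Res}(\delta,Q)=w^2 .$$
*Modulo scaling with weights $(2,1,\dots,1,\deg\delta)$, they form a $k$-rational surface.*

*Proof.* If $\deg\delta=1$, the surface is a plane or a quadric.

If $\deg\delta=2$, a general point satisfies $Q=\alpha\ell^2+\beta\delta$ and $w=\alpha\,\mathrm{Res}(\delta,\ell)$, for a linear form $\ell$ that is unique up to scale. The fibre over $[\ell]\in\mathbf P^1$ is a line if $r\le2$. If $r=3$, the generic fibre is a smooth conic with the rational point $y_i=\ell(t_i)$.

If $r=1$ and $\deg\delta\ge3$, we have a double plane branched along four lines in general position. After resolving the six nodes, these lines give four disjoint $(-1)$-curves. Contracting them yields a surface of degree 6.

If $r=2$ and $\deg\delta=3$, write $Q=y_1^2t^2+2zt+y_2^2$. The surface is a del Pezzo surface of degree 1, with six nodes at the pairwise intersections of the three curves $Q(\theta)=0$, where $\delta(\theta)=0$. On the resolution these become disjoint $(-1)$-curves. Each meets once the $(-1)$-curve
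$$\Lambda:\quad z=y_1y_2,\quad w=\mathrm{Res}(\delta,y_1t+y_2).$$
After contracting them, $\Lambda^2=2$, and $|\Lambda|$ maps the surface birationally onto a quadric. ∎

Now let $j$ be even in Lemma 2.1. With $r=\sqrt{1+t}$, formula (2.1) gives the cubics
$$\chi_\pm=r(p(r^2-1)+q)+\mu(r^2-1)\pm\nu(r^2-1)^{j/2-1}r^{l-2},$$
with discriminants $\Delta_\pm$. In the variable $\mu r$ they are, up to scalars, conjugate cubics over $K(\sqrt D)$, where $D=m^{l+1}n$. The formula for the discriminant of a tower gives $\mathrm{disc}(\delta)\equiv D\Delta_+\Delta_-$. Hence
$$\varepsilon\equiv\Delta_+\Delta_-.\tag{4.1}$$

Whenever (4.1) holds with $\Delta_\pm=P\pm R\sqrt{D_1D_2}$, the field $K'$ is generated over $K$ by $v=(P+\sqrt{\Delta_+\Delta_-})/(D_1R)$. The relation is
$$2vP-R(D_1v^2+D_2)\;=\;2v\Delta_+-\frac R{D_1}\big(D_1v+\sqrt{D_1D_2}\big)^2=0.\tag{4.2}$$
This hypersurface is singular where $\chi_+$ is a cube and $D_1v=-\sqrt{D_1D_2}\ne0$.

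**Theorem 4.2** *$\mathcal A_d$ is rational for $d=4,6,8,10,12,14,18$.*

*Proof.* *The cases $d=6,8,12,14$.* Here (4.1) reads $\varepsilon\equiv\mathrm{Res}_T(\delta_d,Q)$, with the data below. Lemma 4.1 applies in each row.

| $d$ | normalization | $k$ | $\delta_d(T)$ | $Q(T)$ | $t_i$ |
|---|---|---|---|---|---|
| 6 | $p-q=1$ | $\mathbf C(m)$ | $\Delta(T+1,T,m)$ | $T^2-2qT+e^2$ | $\infty,0$ |
| 8 | $q=1$ | $\mathbf C(m)$ | $\Delta(T,1,m)$ | $(T-p)^2-n$ | $\infty$ |
| 12 | $p=1$ | $\mathbf C(q)$ | $\Delta(1,q,T)$ | $T^2-2(m+n)T+(m-n)^2$ | $\infty,0$ |
| 14 | $p=1$ | $\mathbf C(m)$ | $\Delta(1,T,m)$ | $T^2-2qT+e^2$ | $\infty,0$ |

*The case $d=4$.* Take $\mathbf v=(1^8,0^8)$, with fibres $I_8$ at $0$ and $I_4^*$ at $\infty$. As in Lemma 2.1, $S$ is $y^2=x(x^2+ax+nt^4/4)$, where $a$ is a cubic and $a(0)$ is a nonzero square. The linear coefficient of $a$ is nonzero, since there are three moduli. So we may scale to get $a=a_3t^3+a_2t^2+t+1$ and $K=\mathbf C(a_3,a_2,n)$.

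Now $\delta=(a+\nu t^2)(a-\nu t^2)$ and $\prod a(\theta)\equiv n$. Thus (4.1) holds for the cubics $a\pm\nu t^2$. Apply Lemma 4.1 over $\mathbf C(a_3)$, with $t_1=\infty$ and $Q=(T-a_2)^2-n$.

*The case $d=10$.* Use (4.2) with $D_1=q+e$ and $D_2=m(q-e)$, and put $v'=m/v$. Then $\mathcal A_{10}$ is birational to a component of the quartic
$$2P=R\big((q+e)v+(q-e)v'\big)$$
in $\mathbf P^4$. Setting $\chi_+=(r-\sqrt{1-s^2})^3$, we see that this quartic is singular along the curve
$$(p,q,e)=(1,\,4-3s^2,\,s^3),\qquad v=\frac{(1+s)(1-s)^2(2+s)}{2-s},\qquad v'=v(-s).$$
After multiplication by $4-s^2$, these five functions span $\langle1,s^2,s^3,s^4,s^5\rangle$. So the curve is a normal quintic of arithmetic genus one, given in suitable coordinates by $z_i=s^i$ for $i=0,2,3,4,5$. Its ideal $I$ is Gorenstein of codimension 3. In the chart $z_5=1$, its five quadric generators are
$$g_1=z_3-z_4^2,\quad g_2=z_2-z_3z_4,\quad g_3=z_0-z_2z_3,\quad g_4=z_2z_4-z_3^2,\quad g_5=z_0z_4-z_2^2 .$$
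For a prime Gorenstein ideal of codimension 3, the module $I/I^2$ is Cohen–Macaulay [He]. Hence $I^2$ is primary, and the quartic is a quadratic form in the $g_i$.

The $g_i$ define a degenerate case of the classical quadro-cubic Cremona transformation. Explicitly, with $f_i=g_i/g_1$,
$$z_4(f_3-f_2^3+f_2f_4)=f_5-f_2^2f_4,\quad z_3=f_2z_4-f_4,\quad z_2=f_2z_3-f_4z_4,\quad z_0=z_2z_3+f_3g_1 .$$
So the map is an open immersion away from the hypersurfaces $z_5=0$, $g_1=0$ and $f_3=f_2^3-f_2f_4$. All three are rational, the last being linear in $z_0$. Our threefold is either one of these or is birational to a component of a quadric. In both cases it is rational.

*The case $d=18$.* Set $p=1$, $L=m-3q+3$ and $M=2m-9q-18$. Then $27\Delta_\pm=4L^3-(\mu M\pm27\nu)^2$. Equation (4.2), with $D_1=m$, $D_2=729n$ and $R=2M$, gives
$$729n=\frac{4vL^3}{M+v}-vmM.$$
Substitute $u=36-v$, $N=M+v$ and $L=\lambda N/u$. Using $m=3L-M-27$ and $3q=2L-M-24$, the relation $e^2=q^2-n$ becomes
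$$729e^2=u^3+b_1N+b_2N^2/u^3,$$
where
$$b_1=2u^2+(45-3\lambda)u-108(\lambda+3),\qquad b_2=(u-2\lambda)^2\big(u^2+(45+\lambda)u-36\lambda\big).$$
Expansion gives $b_1^2-4b_2=9(\lambda+9)^2u^2+c_1u+c_0$, with $c_0,c_1\in\mathbf C[\lambda]$. In the coordinates $Y=54ue/N$ and $Z=2u^3/N+b_1-3(\lambda+9)u$, the relation is
$$u\big(Y^2-6(\lambda+9)Z+c_1\big)=Z^2-c_0 .$$
Hence $K'=\mathbf C(\lambda,Y,Z)$. ∎

## 5 Moduli of (1,d)-polarized abelian surfaces for d = 16, 20, 24, 30, 36

We now take $\mathbf v=(\mathbf u,\mathbf u)\in E_8^2$, with $\mathbf u$ primitive of norm $d$.

**Lemma 5.1** *$S$ is the pull-back, under a double cover $s^2=Q(t)$, of a rational elliptic surface $Y$ over $K$ whose reducible fibres are given by the roots of $\mathbf u^\perp$. These fibres lie over $K$-points $t_i$, and each $Q(t_i)$ is a nonzero square. If $\delta$ defines the $I_1$ fibres of $Y$, then $\varepsilon\equiv\mathrm{Res}(\delta,Q)$.*

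*Proof.* The involution $(x,y)\mapsto(-y,-x)$ of $E_8^2$ negates $\mathbf v$. Extend it by the identity on $\langle F,O\rangle$ and by $-1$ on $T_d$. Choosing opposite simple roots in the two copies of $E_8$, we may assume that it preserves the ample cone. By the Torelli theorem it comes from a unique non-symplectic involution $\iota$, which is therefore defined over $K$.

The involution $\iota$ exchanges the reducible fibres in pairs. So it acts nontrivially on the base and fixes two smooth fibres pointwise. Then $Y=S/\iota$ is a rational elliptic surface. The statement about the $t_i$ holds because each reducible fibre of $S$ is defined over $K$.

In Lemma 1.1, 2), the two fibres over a multiplicative fibre $Y_z$ contribute $H_1(Y_z)$ and its twist by $\sqrt{Q(z)}$. Hence $\varepsilon\equiv\prod_zQ(z)$. ∎

**Theorem 5.2** *$\mathcal A_{20}$ and $\mathcal A_{30}$ are rational.*

*Proof.* Let $\mathbf u$ be the fundamental weight of norm 20 or 30. Then $\mathbf u^\perp$ is $A_4+A_3$ or $A_4+A_2+A_1$, so $Y$ has $r=2$ or $r=3$ reducible fibres. Counting Euler numbers gives $\deg\delta\le5-r$. Also $\deg\delta\ge1$, since $K'\ne K$. The Mordell–Weil group of $Y$ has a generator $\sigma$ of height $1/d$, whose multiples meet all fibre components.

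Normalize $t$ by three canonical $K$-points. For $d=30$, use the $t_i$. For $d=20$, use the $t_i$ and the fibre in which $6\sigma$ meets $O$; by the height formula this fibre is unique and irreducible. Let $k\subset K$ be generated over $\mathbf C$ by the coefficients of the Tate normal form of $(Y,\sigma)$. By Lemma 1.1, $K$ is generated over $k$ by $Q$ and the $\sqrt{Q(t_i)}$, taken up to scaling.

Letting $Q$ vary freely produces a family of K3 surfaces of Picard number at least 17 with $\operatorname{trdeg}k+2$ moduli. So $\operatorname{trdeg}k\le1$. Hence equality holds, and $Q$ is generic over $k$.

The paramodular group has finite abelianization, so smooth models of $\mathcal A_d$ have irregularity zero. Therefore $k=\mathbf C(\lambda)$, and Lemma 4.1 applies. ∎

For the other three values we use the following vectors. The last column lists the roots of $\mathbf u^\perp$ that are also orthogonal to $\mathbf e=2e_8$.

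| $d$ | $\mathbf u$ | roots of $\mathbf u^\perp$ | $A_{a-1}+A_{a'-1}$ |
|---|---|---|---|
| 16 | $(2,2,2,1,1,1,1,0)$ | $A_6$ | $A_3+A_2$ |
| 24 | $(3,2,2,2,1,1,1,0)$ | $A_5+A_1$ | $A_2+A_2$ |
| 36 | $(4,3,2,2,1,1,1,0)$ | $A_4+2A_1$ | $A_2+A_1$ |

**Lemma 5.3** *$Y$ is the resolved double cover of $\mathbf P^1\times\mathbf P^1$ given by $\sqrt{G(t,\xi)}$, and $Q=G(t,1)$, where $G$ is as follows.*

1) *For $d=16$, $K=\mathbf C(\beta:\beta':\gamma:n)$ with weights $(1,1,1,2)$, and*
$$G/\xi^2=\big(t+(\xi-1)(\beta-\beta'/\xi)\big)^2-n-\beta\gamma(\xi-1).$$

2) *For $d=24$, $K=\mathbf C(U:V:x:y)$, and*
$$G/\xi^2=t^2-2(f+f')t+(f-f')^2,\quad f=U+x(\xi-1),\quad f'=V+y(\xi^{-1}-1).$$

3) *For $d=36$, $K=\mathbf C(U,V,\alpha)$, and*
$$G/\xi^2=t^2-2ff't+f^2+f'^2-1,\quad f=1+(U-1)\xi,\quad f'=-\alpha+(V+\alpha)\xi^{-1}.$$

*Moreover, if $t_\pm$ are the roots of $Q$, then (4.1) holds for the cubics $\chi_\pm=G(t_\pm,\xi)/(\xi-1)$.*

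*Proof.* For a suitable choice of simple roots, $\Sigma=O+2F+(\mathbf e,0)$ is a section, and $\Sigma\cdot\iota\Sigma=2$. Its image $C\subset Y$ is a smooth rational bisection with $C^2=0$. If $\xi$ is a parameter of the pencil $|C|$, then $(t,\xi)$ is a double cover with branch form $G$ of bidegree $(2,4)$. Since $C\cong\Sigma$, we may take $Q$ to be the restriction of $G$ to the value of $\xi$ defining $C$.

The curve $C$ meets two distinct components of each reducible fibre, so $G(t_i,\xi)$ is a square. Put the largest fibre at $t=\infty$. Its remaining components contract to two singular points, of types $A_{a-1}$ and $A_{a'-1}$. Place them at $\xi=0,\infty$, and place $C$ at $\xi=1$. Then
$$G=\xi^2t^2+2\xi G_1t+G_0,\qquad\deg G_1\le2,\quad\deg G_0\le4 .$$

We claim that the quartic form $G_0$ does not vanish at $0$ or $\infty$. Otherwise the corresponding member of $|C|$ has exactly two components of odd multiplicity, and these are disjoint $(-2)$-curves. Then $\mathbf e$ is congruent modulo $2E_8$ to a sum of two orthogonal roots of the form $e_i-e_j$. This is impossible, as all entries of a vector in $2E_8$ have the same parity.

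Consequently the octic $D=\xi^2(G_1^2-G_0)$ vanishes to orders $a$ and $a'$ at $0$ and $\infty$. We treat the three cases in turn.

For $d=16$, this says that $D/\xi^4$ is linear. A translation of $t$ gives 1).

For $d=24$, put the second reducible fibre at $t=0$. Then $G$ has the shape in 2), with $f,f'\in\langle\xi^{-1},1,\xi\rangle$, and $D/\xi^4=4ff'$ has simple poles at $0$ and $\infty$. If one factor were constant, the involution of the $\xi$-line preserving the other would lift to a translation of order 2. But the root lattice of $\mathbf u^\perp$ is primitive in $E_8$, so $Y$ has no torsion sections. Hence each factor has one pole.

For $d=36$, put the other two reducible fibres at $t=\pm1$. Then $G$ has the shape in 3), with $f,f'\in\langle\xi^{-1},1,\xi\rangle$. Now $D/\xi^4=(f^2-1)(f'^2-1)$ has poles of orders 1 and 2 at $0$ and $\infty$. Up to interchanging $f,f'$ and changing both signs, this forces the stated form.

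In all three cases the zeros of $D$ are rational over the field of parameters, and $G$ is a square over that field at each of them. So the components of the singular members of $|C|$ are defined over it. So are $\Sigma$ and the fibre components of $S$. Lemma 1.1 now identifies $K$.

Finally, $\mathrm{disc}_\xi G$ is the discriminant of $Y$. By Lemma 5.1,
$$\varepsilon\equiv\prod_\pm\mathrm{disc}_\xi G(t_\pm,\xi)=\Delta_+\Delta_-\big(\chi_+(1)\chi_-(1)\big)^2.\qquad∎$$

Only the class of $\Delta_+$ in $K(t_+)^*$ modulo squares and $K^*$ matters. So we may compute it using any coordinate on the three zeros of $\chi_+$, even one defined over a biquadratic extension of $K$, provided the result lies in $K(t_+)$.

**Theorem 5.4** *$\mathcal A_{16}$, $\mathcal A_{24}$ and $\mathcal A_{36}$ are rational.*

*Proof.* *The case $d=16$.* In the coordinate $z=1-\beta'/(\beta\xi)$ we find $\chi_\pm=\chi\pm\sqrt n\,\chi_0$, where
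$$\chi=\beta z^2(z-1)+\beta'z^2+\gamma(z-1),\qquad\chi_0=2z(1-z).$$
Use (4.2) with $D_1=1$ and $D_2=n$. Then $\beta,\beta',\gamma,v$ are linear coordinates on the space of binary cubics $g=\chi-v\chi_0$.

Write $\mathrm{disc}(g+s\chi_0)=\sum_{i=0}^4\Delta_i(g)s^i$. Equation (4.2) says that $\sum\Delta_is^{i-2}$ takes the same value at $s=v\pm\sqrt n$. With $\eta=v^2-n$, this is
$$(\Delta_3+2v\Delta_4)\eta^2=\Delta_1\eta+2v\Delta_0 .$$
The linear forms $v$ and $\Delta_3$ are independent, as one sees at $g=z^2$. So the extreme coefficients are coprime, and $\mathcal A_{16}$ dominates the $\mathbf P^3$ of cubics.

Let $k=\mathbf C(\mathbf P^2)$ be the function field of the family of secant lines of the twisted cubic. On the generic secant, $\Delta_0=\kappa\sigma^2$ and $\Delta_1=\sigma\ell$. Here $\kappa\in k^*$, the form $\ell$ is linear, and the quadratic form $\sigma$ defines the two points on the twisted cubic. With $\zeta=\eta/\sigma$, the equation becomes
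$$(\Delta_3+2v\Delta_4)\zeta^2-\ell\zeta-2\kappa v=0,$$
which is linear in the point of the secant. If it determines that point, then $K'=k(\zeta)$. Otherwise $\zeta$ is a common root of two non-proportional polynomials of degree at most 2 over $k$, so $\zeta\in k$ and $K'=\mathbf C(\mathbf P^3)$. In both cases $K'$ is rational.

*The case $d=24$.* Let $U=a^2$, $V=b^2$ and $t_+=(a-b)^2$. Parametrize the conic $G(t_+)=0$ in the $(f,f')$-plane by $f=(a+2z)^2$ and $f'=(b+2z)^2$. The relation $(f-U+x)(f'-V+y)=xy$ gives
$$\chi_+=4z(z+a)(z+b)+x(z+b)+y(z+a).$$
Its discriminant is irreducible and equals $P+abR$, where $P$ is a cubic form and $R$ a quadratic form in $U,V,x,y$. So (4.2), with $D_1=U$ and $D_2=V$, is an irreducible cubic surface over $\mathbf C(v)$.

For $a=1$ and $b=-v$, there is a unique $(x,y)$ for which $\chi_+$ is a cube. This gives a singular point defined over $\mathbf C(v)$. It is exactly a double point, since $\Delta_+$ has an ordinary cusp there as a function of $(x,y)$. Projection from this point proves rationality.

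*The case $d=36$.* Write $[z]=(z+z^{-1})/2$, and let $U=[a]$, $V=[b]$ and $t_+=[ab]$. Parametrize the conic $G(t_+)=0$ by $f=[bz]$ and $f'=[a/z]$. The relation $(f-1)(f'+\alpha)=(U-1)(V+\alpha)$ gives
$$\chi_+=bz^3+(2\alpha ab+a-2)z^2+(2ab-b-2\alpha)z-a .$$
We may take $\Delta_+=\mathrm{disc}(\chi_+)/(ab)^2$, which is invariant under inverting both $a$ and $b$. It is a Laurent polynomial in $b$ with exponents between $-2$ and $2$.

If $V+\alpha=0$, then $\chi_+=(bz-1)^2(z/b-a)$. Hence $\Delta_+=(V+\alpha)\psi(b)$, where $\psi$ has exponents between $-1$ and $1$. Therefore
$$\varepsilon\equiv\psi(b)\psi(b^{-1}),$$
a polynomial of degree at most 2 in $V$ over $\mathbf C(U,\alpha)$.

Its value at $V=1$ is the square of $\psi(1)\in\mathbf C(U,\alpha)$. This is nonzero: as $\alpha\to\infty$, the roots of $\chi_+|_{b=1}$ tend to the distinct points $0,1/a,\infty$. So $K'$ is the function field of a conic over $\mathbf C(U,\alpha)$ with a smooth rational point. ∎

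## 6 The remaining polarizations

*Proof of Theorem 0.2.* Necessity is the theorem of [Gri] quoted in the introduction. For sufficiency, the cases $d\le3$ are in [Ig] and [BL]. After Sections 2–5, only $d=5$ and $d=9$ remain. Both are linear quotients of the kind surveyed in [Pr], and we include the short arguments.

By [HM], $\mathcal A_5$ is birational to $\mathbf P^3/\mathfrak A_5$, where $\mathfrak A_5$ acts on the sections of the Horrocks–Mumford bundle by its standard 4-dimensional representation. This quotient is birational to $M_{0,6}/\mathfrak A_5$. The latter maps to the rational surface $M_{0,5}/\mathfrak A_5$, and the generic fibre is a conic with a point of degree 5. So $\mathcal A_5$ is rational.

By [GP1], §3, $\mathcal A_9^{lev}$ is birational to a $\mathbf P^3$ of Heisenberg-invariant spaces of quadrics. The group $\mathrm{PSL}_2(\mathbf Z_9)$ acts on it faithfully, by projective transformations. The kernel $N\cong\mathbf Z_3^3$ of reduction modulo 3 is an irreducible module for $\mathrm{PSL}_2(\mathbf Z_3)=\mathfrak A_4$. Having odd dimension, it carries no nonzero invariant alternating form.

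Hence $N$ is diagonalizable, and it is the 3-torsion of a maximal torus. So $\mathbf P^3/N\cong\mathbf P^3$. Every 4-dimensional projective representation of $\mathfrak A_4$ is reducible, say $V_1\oplus V_2$. Thus $\mathcal A_9$ is birationally a $\mathbf P^1$-bundle with a section over the unirational surface $(\mathbf P(V_1)\times\mathbf P(V_2))/\mathfrak A_4$. By Castelnuovo's theorem it is rational. ∎

**Question 6.1** All of the above is over $\mathbf C$. Are the twenty spaces of Theorem 0.2 rational over $\mathbf Q$?
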